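\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tabularx}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}

\title{Approximating Minimum Degree $k$-Edge-Connected Subgraphs\\ Within an Additive Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of finding a $k$-edge-connected spanning subgraph subject to degree bounds $b_v$. We give a polynomial-time algorithm that either certifies infeasibility or returns a $k$-edge-connected subgraph violating each bound by at most an absolute constant. Earlier algorithms either violate the bounds by $\min\{3k,b_v+2\}$ or lose connectivity. In particular, the smallest possible maximum degree of a $k$-edge-connected spanning subgraph can be approximated within an additive term independent of $k$.

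The algorithm applies iterative rounding to a projection of the cut relaxation. We show that a single half-integral configuration is responsible whenever the iteration stalls. These configurations are set aside along cycles, and are rounded together at the end as an orientation problem guided by a thin spanning tree.

The constant bound uses the recent strong thin tree theorem as a black box. With the older thin trees of Asadpour et al., the same proof gives violation $O(\log b_v/\log\log b_v)$.
\end{abstract}

\section{Introduction}

Connectivity requirements and degree bounds are two basic kinds of constraints in network design. The first asks for many edges across every cut, and the second for few edges at every node. Meeting both exactly is NP-hard, since a 2-edge-connected spanning subgraph of maximum degree two is a Hamiltonian cycle. The usual goal is therefore to meet the connectivity requirement and to exceed the degree bounds by as little as possible.

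For spanning trees, the answer is known. F\"urer and Raghavachari \cite{FR} find a tree whose maximum degree is within one of the optimum. Goemans \cite{Goe} obtained violation two together with optimal cost, and Singh and Lau \cite{SL} reduced the violation to one.

For higher connectivity, the known guarantees are much weaker. Consider edge-connectivity requirements of at most $k$ between node pairs, and degree bounds $b_v$. Lau, Naor, Salavatipour, and Singh \cite{LNSS} obtained degrees at most $2b_v+3$, which Louis and Vishnoi \cite{LV} improved to $2b_v+2$. Lau and Singh \cite{LS} gave the first additive bound, $b_v+O(k)$, and Lau and Zhou \cite{LZ} achieved $\min\{b_v+3k,\,2b_v+2\}$. All of these algorithms also approximate the cost within a factor of two.

Lau and Singh also showed that the natural linear program forces an additive loss of $\Omega(k)$. For example, take $K_{2,2k}$, require the subgraph to be connected, and require $k$ edge-disjoint paths between the two nodes of the small side. Value $1/2$ on every edge gives these two nodes degree $k$, whereas one of them has degree at least $3k/2$ in every integral solution. The requirements here are not uniform. It has remained open whether the additive term must grow with $k$ in the central case of $k$-edge-connectivity, even in the absence of costs. We show that it need not.

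\begin{center}
\fbox{\parbox{0.88\linewidth}{
\smallskip
Degree-Bounded $k$-Edge-Connected Spanning Subgraph Problem

\smallskip
\begin{tabularx}{\linewidth}{lX}
\textit{Input:}& An undirected multigraph $G=(V,E)$, an integer $k\ge1$, and integers $a_v\le b_v$ for $v\in V$.\\
\textit{Find:}& A set $H\subseteq E$ such that $(V,H)$ is $k$-edge-connected and every node $v$ has degree between $a_v$ and $b_v$.
\end{tabularx}
}}
\end{center}

The closest recent work relaxes the connectivity instead. Following Hershkowitz, Klein, and Zenklusen \cite{HKZ}, Kumar and Swamy \cite{KS} find a subgraph of at most optimal cost with degree violation two. It is only $(k-2)$-edge-connected for even $k$, and $(k-3)$-edge-connected for odd $k$. Simply adding the missing edges does not solve our problem, because the edges that can repair many different cuts may all meet the same node. For exact connectivity, \cite{KS} lists the bound of Lau and Zhou as the state of the art, and we know of no later improvement.

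Our approach resembles that of Singh and V\'egh \cite{SV} to minimum cost connectivity orientation, a problem without degree bounds. They project away the variables that do not affect the quantity being approximated. They then arrange the tight constraints of the projection in a forest, and handle a member with a single child by subtracting the child's constraint from its own. Our argument has similar steps. The variables we project away are the edges with no end at a node whose degree is still being enforced; the same edges are singled out by the rounding rule of \cite{LS}. Our projection is again described by cuts, so Jain's laminar basis \cite{Jain} takes the place of the cross-free partitions of \cite{SV}.

The count on this forest fails at just one configuration. A set and its child divide the nodes into three parts, and the middle part sends one edge of value $1/2$ to each of the other two. We call this a \emph{fork}. We show that whenever the iteration stalls, the forks contain a cycle. A cycle of forks contributes an integer to every cut that remains relevant. It can therefore be frozen, and the iteration continues.

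At the end we must select one edge from each fork, which amounts to orienting an Eulerian graph. The error this causes on a cut is a sum of two terms. The first is absorbed by slack already present in the cut. The second splits into one summand per node, and each summand can be repaired with unselected edges of that node. A thin spanning tree lets us choose the orientation so that constantly many repair edges per node suffice.

Several other ingredients come from earlier work. Treating a nearly integral tight set as a single node is also a step in \cite{HKZ}. Lemma~\ref{lem:phi} is modelled on the odd-vertex pairings of Nash-Williams \cite{NW}. Two-colouring a union of two matchings is the classical way to balance two permutations; see \cite{Spe}. Thin trees were introduced as a rounding tool by Asadpour et al.\ \cite{AGM}.

\subsection{Formal Statement of Results}

\begin{theorem}\label{thm:main}
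There is an absolute constant $C$ and a deterministic polynomial-time algorithm with the following guarantee. Given an instance of the Degree-Bounded $k$-Edge-Connected Spanning Subgraph Problem, it either correctly reports that the instance is infeasible, or returns a $k$-edge-connected spanning subgraph in which every node $v$ has degree between $a_v-C$ and $b_v+C$.
\end{theorem}

We derive this from a rounding theorem, for which we need some notation. Graphs are loopless, have at least two nodes, and may have parallel edges. A \emph{cut} is a set $X$ with $\emptyset\ne X\subsetneq V$. We write $\delta(X)$ for the set of edges with exactly one end in $X$, and $d_H(X)=|H\cap\delta(X)|$. For a vector $x$ and an edge set $J$, let $x(J)=\sum_{e\in J}x_e$. A vector $x\in[0,1]^E$ is \emph{$k$-connected} if $x(\delta(X))\ge k$ for every cut $X$.

We use the algorithmic form of the strong thin tree theorem, from manuscripts of September 2026.

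\begin{theorem}[OpenAI \cite{OAI1,OAI2}]\label{thm:thin}
There is an absolute constant $\alpha\ge1$ and a deterministic polynomial-time algorithm that, given a $\lambda$-edge-connected multigraph, finds a spanning tree $T$ with $d_T(X)\le\frac{\alpha}{\lambda}|\delta(X)|$ for every cut $X$.
\end{theorem}

This theorem is applied once, in Lemma~\ref{lem:order}. Remark~\ref{rem:older} gives the bound we obtain without it.

\begin{theorem}\label{thm:round}
Given a rational $k$-connected vector $x$, one can find in polynomial time a $k$-edge-connected spanning subgraph $(V,H)$, contained in the support of $x$, such that
\[
x(\delta(v))-14\ \le\ d_H(v)\ \le\ x(\delta(v))+\lceil 24\alpha\rceil+14\qquad\text{for all }v\in V.
\]
\end{theorem}

Theorem~\ref{thm:round} is proved in Section~\ref{sec:alg}, and gives Theorem~\ref{thm:main} with $C=\lceil24\alpha\rceil+14$. Applying it to the constant vector $k/\lambda$ gives a structural statement.

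\begin{corollary}
If $G$ is $\lambda$-edge-connected and $1\le k\le\lambda$, then $G$ has a $k$-edge-connected spanning subgraph $(V,H)$ with $|d_H(v)-\frac k\lambda d_E(v)|\le C$ for every node $v$.
\end{corollary}

\section{Approximation Algorithm for Degree-Bounded Subgraphs}\label{sec:alg}

The rounding has two stages. The first is the iterative algorithm of Section~\ref{sec:iter}. It turns $x$ into a half-integral vector with the structure described in Section~\ref{sec:system}. Its progress rests on Theorem~\ref{thm:extreme}, which is proved in Section~\ref{sec:extreme}. Sections~\ref{sec:split} and~\ref{sec:order} bound the cuts of the half-integral vector and construct a linear order of the nodes. The second stage, in Section~\ref{sec:final}, uses this order to round the remaining edges.

\subsection{Linear Programming Formulations}

The natural relaxation is
\begin{equation}\tag{LP1}\label{lp1}
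\begin{aligned}
x(\delta(X))&\ge k &&\text{for every cut }X,\\
a_v\le x(\delta(v))&\le b_v&&\text{for every }v\in V,\\
\mathbf 0\le x&\le\mathbf 1.
\end{aligned}
\end{equation}
It can be solved by the ellipsoid method, using a minimum cut algorithm for separation. If it is infeasible, then so is the instance. Otherwise, applying Theorem~\ref{thm:round} to a solution proves Theorem~\ref{thm:main}.

\begin{remark}\label{rem:stall}
The following example shows the difficulty. Let $k$ be odd, and take a path $w,v_1,\dots,v_{k+1},w'$ in which consecutive nodes are joined by $(k-1)/2$ parallel edges of value one. Join every $v_i$ to both $w$ and $w'$ by edges of value $1/2$. A cut separating $w$ from $w'$ has value at least $(k-1)/2+(k+1)/2$, and any other cut has value at least $(k-1)+1$.

The singletons $\{v_i\}$ and the proper initial segments of the path have value exactly $k$. These equations determine all fractional values, so this is an extreme point. Every fractional edge meets $w$ or $w'$, and rounding them all up raises these two degrees by $(k+1)/2$.
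\end{remark}

A \emph{fork} consists of a node set $D$, called its \emph{block}, and two distinct edges of $\delta(D)$. For each of these edges, the end in $D$ is its \emph{tip} and the other end is its \emph{owner}. The two tips may coincide. A set $X$ \emph{splits} $D$ if both $D\cap X$ and $D\setminus X$ are nonempty. It \emph{separates} two nodes if it contains one of them and not the other.

The algorithm maintains a vector $y\in[0,1]^E$ and a family $\FF$ of \emph{frozen} forks, whose edges have value $1/2$. We use the following terms for the current state.
\begin{itemize}
\item An edge is \emph{live} if $0<y_e<1$ and it belongs to no frozen fork. Let $F$ be the set of live edges.
\item A node is a \emph{hub} if it meets at least $14$ live edges. Let $W$ be the set of hubs.
\item A cut is \emph{intact} if it splits no block of $\FF$. An intact cut $X$ is \emph{tight} if $y(\delta(X))=k$.
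\end{itemize}
The residual system, in variables $z$, is
\begin{equation}\tag{LP2}\label{lp2}
\begin{aligned}
z(\delta(X))&\ge k &&\text{for every intact cut }X,\\
z(\delta(w))&=y(\delta(w))&&\text{for every }w\in W,\\
z_e&=y_e&&\text{for every }e\notin F,\\
\mathbf 0\le z&\le\mathbf 1.
\end{aligned}
\end{equation}
A live edge with no hub end appears in no degree equation, and increasing it preserves every cut constraint. Projecting its variable away is thus the same as fixing it at one.

\subsubsection{Iterative Rounding Algorithm}\label{sec:iter}

The first stage is shown in Figure~\ref{fig:alg}. The vector $y$ is feasible for \eqref{lp2} throughout.

\begin{figure}[ht]
\centering
\fbox{\parbox{0.93\linewidth}{
\textit{Input:} A $k$-connected vector $x$.\\
\textit{Output:} A half-integral vector $y$ and a family $\FF$ of forks.
\begin{enumerate}
\item Set $y\gets x$ and $\FF\gets\emptyset$.
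\item While there is a live edge:
\begin{enumerate}
\item If some live edge has no hub end, set its value to one and begin the next iteration.
\item Replace $y$ by an extreme point of \eqref{lp2}. If some edge of $F$ becomes integral, begin the next iteration.
\item Take the forks given by Theorem~\ref{thm:extreme}, and regard each as a link between its two owners. Find a cycle of links and add its forks to $\FF$.
\end{enumerate}
\item Return $(y,\FF)$.
\end{enumerate}
}}
\caption{The first stage of the rounding.}\label{fig:alg}
\end{figure}

\begin{theorem}\label{thm:extreme}
Whenever step 2(c) is reached, one can find in polynomial time at least $|W|$ pairwise disjoint tight cuts with the following property. Each contains no hub and meets exactly two live edges, both of value $1/2$.
\end{theorem}

At step 2(c), every live edge has a hub end, so $W\neq\emptyset$. Each cut in the theorem forms a fork with its two live edges, and both owners are hubs. A multigraph on $W$ with at least $|W|$ links has a cycle, where loops and pairs of parallel links count as cycles. Hence the step can be carried out.

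\begin{claim}\label{cl:integer}
At every point of the algorithm, $y(\delta(X)\setminus F)$ is an integer for every intact cut $X$.
\end{claim}
\begin{proof}
Only frozen edges need to be considered. Both tips of a frozen fork lie on the same side of $X$. Modulo two, the number of its edges in $\delta(X)$ therefore equals the number of its edges whose owner is in $X$. Forks are frozen along cycles, so every node owns an even number of frozen edges. Thus $\delta(X)$ contains an even number of them.
\end{proof}

\subsection{Fork Systems}\label{sec:system}

The second stage uses only the following properties of the output. Recall that a family is \emph{laminar} if any two of its members are disjoint or nested. The \emph{children} of a member are the maximal members properly contained in it.

\begin{definition}
A vector $y\in\{0,\frac12,1\}^E$ and a family $\FF$ of forks form a \emph{fork system} if the following hold.
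\begin{itemize}
\item[(F1)] Each edge of value $1/2$ belongs to exactly one fork, and no other edge belongs to a fork. Every node owns an even number of edges.
\item[(F2)] The blocks are distinct and form a laminar family. The tips of a fork lie in no child of its block.
\item[(F3)] Every block $D$ has $y(\delta(D))=k$. If $\emptyset\ne Y\subsetneq D$ splits no child of $D$, then $y(\delta(Y))\ge k$. If $Y$ also separates the tips of $D$, then $y(\delta(Y))\ge k+\frac12$.
\item[(F4)] Every cut $X$ that splits no block has $y(\delta(X))\ge k$.
\end{itemize}
\end{definition}

By (F2), each node is a tip of at most one fork.

\begin{lemma}\label{lem:stage1}
The algorithm in Figure~\ref{fig:alg} runs in polynomial time and returns a fork system. The support of $y$ is contained in that of $x$, and $|y(\delta(v))-x(\delta(v))|\le13$ for every node $v$.
\end{lemma}
\begin{proof}
Only live edges change value, and the set of live edges shrinks in every iteration. The degree of a node stays equal to $x(\delta(v))$ while it is a hub. Afterwards at most $13$ of its edges change, each by less than one in total. In particular, the right-hand sides in \eqref{lp2} keep polynomial size, and step 2(b) takes polynomial time.

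Properties (F1) and (F4) follow from the construction. Once a fork is frozen, no live edge meets its block. A new block $D$ is intact and meets live edges, so every earlier block is disjoint from $D$ or properly contained in it. No earlier block contains a tip of $D$, and no later block is contained in $D$. Blocks frozen in the same step are disjoint. This gives (F2).

For (F3), consider the moment just before $D$ is frozen. No edge meeting $D$ changes after this moment. The cut $D$ is tight and $Y$ is intact, so $y(\delta(Y))\ge k$. If $Y$ separates the tips, then the live edges contribute exactly $1/2$ to $y(\delta(Y))$. Claim~\ref{cl:integer} now gives $y(\delta(Y))\ge k+\frac12$.
\end{proof}

\subsection{Extreme Point Solutions}\label{sec:extreme}

\begin{proof}[Proof of Theorem~\ref{thm:extreme}]
For a cut $S$, let $\chi(S)\in\{0,1\}^F$ be the incidence vector of $\delta(S)\cap F$. Fix a hub $r$. The intact cuts are the cuts of the graph obtained by contracting the maximal blocks, and $y$ is $k$-connected in that graph.

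We use the standard uncrossing lemma \cite{Jain} (see also \cite[Chapter 4]{LRS}). It states that if every cut of a nonnegatively weighted graph has value at least $k$, then any maximal laminar family of cuts of value $k$ avoiding $r$ spans all cuts of value $k$. Here cuts are regarded as incidence vectors on the edges of positive weight. Minimum cuts can be listed in polynomial time, so such a family can be computed.

We thus obtain a laminar family $\LL$ of tight cuts whose vectors $\chi(S)$ form a basis for the span of the vectors of all tight cuts. Since $y$ is an extreme point and is fractional on $F$,
\begin{equation}\label{eq:rank}
|F|\le|\LL|+|W|.
\end{equation}

By Claim~\ref{cl:integer}, $y(\delta(S)\cap F)$ is an integer for every tight $S$. As no live edge has an integral value, we obtain the following fact.
\begin{itemize}
\item[$(*)$] If a nonzero integer combination of the vectors $\chi(S)$, $S\in\LL$, has all its entries in $\{0,\pm1\}$, then at least two entries are nonzero.
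\end{itemize}

Call a live edge a \emph{spoke} if exactly one of its ends is a hub, and say that it \emph{ends in} any set containing its other end. Let $s$ be the number of spokes, and $q$ the number of live edges joining two hubs. Then $|F|=s+q$ and $s+2q\ge14|W|$. We divide the members of $\LL$ into three kinds.

\medskip\noindent
\textbf{Hub-free sets.} Let $Y\in\LL$ contain no hub. Subtracting the vectors of its children from $\chi(Y)$ leaves the incidence vector of the spokes that end in $Y$ but in no child. This vector is nonzero by linear independence. By $(*)$ there are at least two such spokes, and we assign them to $Y$. No spoke is assigned twice.

\medskip\noindent
\textbf{Chain sets.} Call $S\in\LL$ a chain set if it contains a hub and has a child $R$ with $R\cap W=S\cap W$. Its \emph{layer} is $S\setminus R$. Any smaller member of $\LL$ that lies in $S$ and contains a hub lies in $R$. It follows that different chain sets have disjoint layers. By laminarity, a hub-free member of $\LL$ that meets a layer is contained in it.

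Consider the partition $\{R,\ S\setminus R,\ V\setminus S\}$. The vector $\chi(S)-\chi(R)$ is supported exactly on the spokes ending in the layer. Its entry is $-1$ if the hub of the spoke is in $R$, and $+1$ if the hub is in $V\setminus S$. Let $n_S$ be the number of these spokes, and $\ell_S$ the number of hub-free members of $\LL$ inside the layer. Then $n_S\ge2$ by $(*)$, and $\ell_S\le\lfloor n_S/2\rfloor$ by the assignment above. Consequently
\[
\ell_S+1\le\tfrac34n_S\qquad\text{unless $n_S=2$ and $\ell_S=1$.}
\]
Call $S$ \emph{exceptional} in the latter case, in which $\ell_S+1=\frac34n_S+\frac12$.

Suppose $S$ is exceptional. Let $D$ be the hub-free member in its layer, and let $e,e'$ be the two spokes. They are the only live edges meeting $D$, and $y_e+y_{e'}$ is an integer, hence equal to one. The vectors $\chi(S)-\chi(R)$ and $\chi(D)$ are independent, so the first has opposite signs on $e$ and $e'$. Hence $y_e-y_{e'}$ is an integer as well, and $y_e=y_{e'}=1/2$. Thus $D$ has the property in the theorem. Different exceptional sets give disjoint sets $D$.

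\medskip\noindent
\textbf{The remaining sets.} These contain a hub and are not chain sets. Their intersections with $W$ are distinct: two members with the same nonempty intersection are nested, and the larger is then a chain set. These intersections form a laminar family on $W$, so there are at most $2|W|$ of them.

\medskip
Let $p$ be the number of exceptional sets. The hub-free members outside all layers number at most half the spokes ending outside all layers. Summing over the three kinds gives
\[
|\LL|\le\tfrac34s+\tfrac12p+2|W|.
\]
Together with \eqref{eq:rank}, this yields
\[
p\ \ge\ \tfrac12s+2q-6|W|\ \ge\ \tfrac12(s+2q)-6|W|\ \ge\ |W|.\qedhere
\]
\end{proof}

\subsection{Cuts That Split Blocks}\label{sec:split}

From now on, fix a fork system $(y,\FF)$. For a cut $X$, let $\mu(X)$ be the number of forks whose tips are separated by $X$, and define
\[
\varphi(X)=y(\delta(X))-\tfrac12\mu(X).
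\]
The next lemma says that a cut can afford to lose $1/2$ for each such fork.

\begin{lemma}\label{lem:phi}
Every cut $X$ satisfies $\varphi(X)\ge k$.
\end{lemma}
\begin{proof}
We use induction on the number of blocks split by $X$. If there are none, then $\mu(X)=0$ and (F4) applies. Otherwise, let $D$ be a minimal split block. Since $\varphi$ is symmetric and $D\ne V$, we may replace $X$ by its complement if necessary and assume that $X'=X\setminus D$ is nonempty. Every block split by $X'$ is split by $X$, and $X'$ does not split $D$. Hence $\varphi(X')\ge k$ by induction.

Let $\varepsilon=1$ if $X$ separates the tips of $D$, and $\varepsilon=0$ otherwise. Blocks properly contained in $D$ are split by neither $X$ nor $X'$. Blocks not contained in $D$ have no tip in $D$, by (F2). Therefore $\mu(X)=\mu(X')+\varepsilon$. Posimodularity of the cut function, followed by (F3), gives
\[
y(\delta(X))\ \ge\ y(\delta(X'))+y(\delta(D\setminus X))-y(\delta(D))\ \ge\ y(\delta(X'))+\tfrac12\varepsilon.
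\]
Thus $\varphi(X)\ge\varphi(X')\ge k$.
\end{proof}

\subsection{The Linear Order}\label{sec:order}

Given a linear order of $V$, let $t(X)$ be the number of pairs of consecutive nodes that are separated by $X$.

\begin{lemma}\label{lem:order}
If $k\ge6$, one can find in polynomial time a linear order of $V$ such that $t(X)\le24\alpha\,\varphi(X)/k$ for every cut $X$.
\end{lemma}

A tree that is thin with respect to $y$ does not suffice, because $\varphi(X)$ may be much smaller than $y(\delta(X))$ when $X$ splits many nested blocks. We first remove the edges responsible for this. Assume $k\ge6$ throughout this subsection.

For a block $D$, let $E_D$ be the set of edges of positive value that have both ends in $D$ but do not lie inside a child of $D$. These sets are pairwise disjoint. Let $K_D$ be the graph obtained from $(D,E_D)$ by contracting each child to a node, with weights $y$. A contracted child has weighted degree at most $k$ in $K_D$.

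The weight of the edges between $Y\subseteq D$ and $D\setminus Y$ equals $\frac12\big(y(\delta(Y))+y(\delta(D\setminus Y))-k\big)$. Hence (F3) gives
\begin{equation}\label{eq:cell}
\text{every cut of $K_D$ has weight at least $\tfrac k2$, and at least $\tfrac{k+1}2$ if it separates the tips.}
\end{equation}

Suppose $D$ has distinct tips $u,u'$. A \emph{narrow triple} $(A,Q,B)$ consists of a contracted child $Q$ and a partition of the other nodes of $K_D$ into sets $A\ni u$ and $B\ni u'$, such that the edges between $A$ and $B$ have total weight $1/2$. There is then exactly one edge between $A$ and $B$, which we call a \emph{bypass}. Bypasses can be found by deleting each child and each edge in turn.

Let $Z$ be the set of bypasses of all blocks. Let $y'$ be obtained from $y$ by setting the entries on $Z$ to zero.

\begin{claim}\label{cl:cell}
Every cut of $K_D$ has $y'$-weight at least $k/2-1$.
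\end{claim}
\begin{proof}
We first show that the narrow triples of $D$ form a chain. Let $(A,Q,B)$ and $(A',Q',B')$ be narrow triples with bypasses $f$ and $f'$. By \eqref{eq:cell}, every cut of $K_D$ has $y$-weight at least three.

Suppose $Q=Q'$. Each of $A\cap A'$ and $B\cap B'$ separates the tips, and every edge leaving it is $f$, $f'$, or an edge to $Q$. By \eqref{eq:cell}, these two sets together receive weight at least $k-1$ from $Q$. The weight leaving $A\cap B'$ is therefore at most two, so this set is empty. The same holds for $A'\cap B$, and the triples coincide.

Suppose $Q\ne Q'$. If $Q'\in B$ and $Q\in B'$, then only $f$ and $f'$ can leave $A\cap A'$. This set contains $u$, a contradiction. The case $Q'\in A$, $Q\in A'$ is excluded in the same way using $B\cap B'$. After possibly exchanging the triples, we have $Q'\in B$ and $Q\in A'$. Now only $f$ and $f'$ can leave $A\cap B'$, so this set is empty. Hence $A\cup\{Q\}\subseteq A'$.

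We may thus number the narrow triples $(A_i,Q_i,B_i)$, $1\le i\le m$, so that $A_i\cup\{Q_i\}\subseteq A_{i+1}$ for $i<m$. Let $f_i$ be the bypass of the $i$th triple. Put $A_0=B_{m+1}=\emptyset$. For $0\le i\le m$, let $P_i$ be the set of nodes of $K_D$ outside $A_i\cup B_{i+1}$. These sets cover all nodes, and $Q_i\in P_{i-1}\cap P_i$. No bypass has both ends in $P_i$, since $f_j$ has an end in $A_i$ if $j\le i$, and an end in $B_{i+1}$ if $j>i$.

Any cut $Y$ of $K_D$ splits some $P_i$. Extend $Y\cap P_i$ to a cut $Y^*$ of $K_D$ by placing $A_i$ on the side of $Q_i$ (if $i\ge1$) and $B_{i+1}$ on the side of $Q_{i+1}$ (if $i<m$). Apart from $f_i$ and $f_{i+1}$, every edge crossing $Y^*$ has both ends in $P_i$. These edges also cross $Y$, are not bypasses, and have total weight at least $k/2-1$.
\end{proof}

\begin{claim}\label{cl:compare}
Every cut $X$ of $G$ satisfies $k/2-1\le y'(\delta(X))\le4\varphi(X)$.
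\end{claim}
\begin{proof}
If $X$ splits no block, then it is crossed by no bypass, and the lower bound follows from (F4). Otherwise, apply Claim~\ref{cl:cell} to a minimal split block.

For the upper bound, we count the blocks whose tips are separated by $X$. The split blocks form a forest under containment. Each leaf $D$ of this forest has $y'(\delta(X)\cap E_D)\ge k/2-1\ge2$. Hence there are at most $y'(\delta(X))/2$ leaves, and at most that many blocks with two or more split children.

Now let $D$ have separated tips and at most one split child. We show that $\delta(X)\cap E_D$ contains a bypass or has $y'$-weight at least one. If no child is split, this follows from Claim~\ref{cl:cell}. If exactly one child $Q$ is split, then $X$ divides the other nodes of $K_D$ into sets $A\ni u$ and $B\ni u'$. Let $\omega$ be the $y$-weight between $A$ and $B$. Adding the bounds \eqref{eq:cell} for $A$ and $B$ gives $2\omega+k\ge k+1$. If $\omega=1/2$, then $(A,Q,B)$ is narrow and its bypass crosses $X$. Otherwise $\omega\ge1$, and the edges between $A$ and $B$ either include a bypass or have $y'$-weight at least one.

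Since the sets $E_D$ are disjoint, we conclude that
\[
\mu(X)\le|\delta(X)\cap Z|+\tfrac32\,y'(\delta(X)).
\]
As $y(\delta(X))=y'(\delta(X))+\frac12|\delta(X)\cap Z|$, this gives $\varphi(X)\ge y'(\delta(X))/4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:order}]
By Claim~\ref{cl:compare}, the multigraph with $2y'_e$ copies of each edge $e$ is $(k-2)$-edge-connected. Let $T$ be the tree given by Theorem~\ref{thm:thin}. Order the nodes by their first appearance in a depth-first traversal of $T$. The traversal uses each tree edge twice, so
\[
t(X)\le2d_T(X)\le\frac{4\alpha}{k-2}\,y'(\delta(X))\le\frac{16\alpha}{k-2}\,\varphi(X)\le\frac{24\alpha}{k}\,\varphi(X).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:round}}\label{sec:final}

Let $(y,\FF)$ be the fork system from Lemma~\ref{lem:stage1}, and put $L=\lceil24\alpha\rceil$. If $k\ge6$, take the order from Lemma~\ref{lem:order}. If $k\le5$, take any order of $V$.

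For each node $w$, sort the edges it owns by the positions of their tips, breaking ties arbitrarily. Pair the first with the second, the third with the fourth, and so on. This is possible by (F1). We now have two perfect matchings on the set of edges of value $1/2$: the forks and these pairs. Their union is bipartite, so we can \emph{select} a set containing exactly one edge of every fork and exactly one edge of every pair. Directing each link towards the owner of its selected edge gives an Eulerian orientation of the links.

Let $J$ consist of the edges of value one and the selected edges. Let $U$ be the set of unselected edges of value $1/2$. For a cut $X$ and $w\in X$, let $n_w(X)$ be the number of edges of $U$ with owner $w$ and tip outside $X$.

\begin{lemma}\label{lem:error}
Every cut $X$ satisfies
\[
d_J(X)\ \ge\ \varphi(X)-\sum_{w\in X}\min\{n_w(X),\,t(X)\}.
\]
\end{lemma}
\begin{proof}
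Let $\sigma_e=1$ for selected edges and $\sigma_e=-1$ for $e\in U$. Write $[\,\cdot\,]$ for an indicator. Summing over the edges of value $1/2$, we have
\[
d_J(X)=y(\delta(X))+\tfrac12\sum_e\sigma_e\,[e\in\delta(X)].
\]
An edge $e$ with owner $w$ and tip $u$ satisfies
\begin{equation}\label{eq:identity}
[e\in\delta(X)]=[u\in X]-[w\in X]+2\,[w\in X,\ u\notin X].
\end{equation}
We multiply by $\sigma_e/2$ and sum the three terms separately. The two edges of a fork have opposite signs, so the first term contributes at least $-\mu(X)/2$. The signs of the edges owned by any one node add up to zero, so the second term contributes nothing.

The third term contributes, for each $w\in X$, the sum of the signs of its edges with tip outside $X$. This sum is at least $-n_w(X)$. It is also at least $-t(X)$. Indeed, a pair contributes zero unless $X$ separates its two tips, in which case it contributes at least $-1$. Between two separated tips there are two consecutive nodes separated by $X$. Different pairs of $w$ give different such consecutive nodes, because the pairs were formed in sorted order.
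\end{proof}

Next we show that $L$ further units of capacity at each owner compensate for this error. Define
\[
g(X)=d_J(X)+\sum_{w\in X}\min\{n_w(X),\,L\}.
\]

\begin{lemma}\label{lem:g}
Every cut $X$ satisfies $g(X)\ge k$.
\end{lemma}
\begin{proof}
Let $h$ be the number of nodes $w\in X$ with $n_w(X)>L$. If $hL\ge k$, these nodes alone give $g(X)\ge k$. Assume $hL<k$. For each other node of $X$, its term in $g(X)$ equals $n_w(X)$, which covers its loss in Lemma~\ref{lem:error}. Therefore
\[
g(X)\ \ge\ \varphi(X)-h\,(t(X)-L).
\]
If $h=0$, Lemma~\ref{lem:phi} finishes the proof. If $h\ge1$, then $k>L\ge24$, so Lemma~\ref{lem:order} applies and gives $t(X)-L\le L(\varphi(X)-k)/k$. Since $\varphi(X)\ge k$ and $hL<k$,
\[
g(X)\ \ge\ \varphi(X)-\frac{hL}{k}\,(\varphi(X)-k)\ \ge\ k.\qedhere
\]
\end{proof}

The function $g$ lets a node use different edges for different cuts. The last step shows that a single choice works for all cuts.

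\begin{lemma}\label{lem:repair}
One can find in polynomial time a set $U'\subseteq U$, with at most $L$ edges of each owner, such that $(V,J\cup U')$ is $k$-edge-connected.
\end{lemma}
\begin{proof}
Fix a node $r$. We delete edges from $U$, updating $n_w$ and $g$ accordingly. We maintain $g(X)\ge k$ for every cut $X$ with $r\notin X$, which holds initially by Lemma~\ref{lem:g}. The edges owned by $r$ do not occur in these inequalities, and we delete all of them from $U$.

Build a digraph on $V$ and an additional node $w^*$ for each $w\in V$. Replace each edge of $J$ by two opposite arcs of capacity one. Add an arc $(w,w^*)$ of capacity $L$ for every $w$. For each edge of $U$ with owner $w$ and tip $u$, add an arc $(w^*,u)$ of capacity one. Consider the node sets whose intersection with $V$ is $X$. The nodes $w^*$ can be placed independently, so the minimum capacity leaving such a set is exactly $g(X)$.

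Process the nodes $w\ne r$ one at a time. By the invariant and the max-flow min-cut theorem, the current digraph has an integral flow of value $k$ from $w$ to $r$. At most $L$ arcs leaving $w^*$ carry flow. Delete the other arcs leaving $w^*$, and delete the corresponding edges from $U$. If $w\notin X$, then $g(X)$ is unchanged. If $w\in X$ and $r\notin X$, the flow is still present and shows that $g(X)\ge k$. Thus the invariant is maintained.

Let $U'$ be the set that remains at the end. Every cut $X$ avoiding $r$ has $d_{J\cup U'}(X)\ge g(X)\ge k$, and the other cuts are complements of these.
\end{proof}

We return $H=J\cup U'$. It is $k$-edge-connected and lies in the support of $x$. It remains to compare $d_H(v)$ with $y(\delta(v))$.

Exactly half of the edges owned by $v$ are selected, and at most $L$ more lie in $U'$. Moreover, $v$ is a tip of at most one fork, and $H$ contains at least one edge of that fork. The edges with tip $v$ therefore change its degree by an amount between $-1/2$ and $1$. Hence
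\[
-\tfrac12\ \le\ d_H(v)-y(\delta(v))\ \le\ L+1.
\]
Together with Lemma~\ref{lem:stage1}, this proves Theorem~\ref{thm:round}. \qed

\begin{remark}\label{rem:older}
Theorem~\ref{thm:thin} can be avoided at the price of a slowly growing violation. The lemmas of this subsection remain valid if each owner $w$ has its own order of the tips of its edges and its own integer budget $L_w\ge24$. For $k\ge6$, we need the corresponding count $t_w$ to satisfy $t_w(X)\le L_w\varphi(X)/k$. In Lemma~\ref{lem:g}, the quantity $hL$ is replaced by the sum of $L_w$ over the nodes $w\in X$ with $n_w(X)>L_w$.

To obtain such an order, take $4y'_e$ copies of each edge $e$. This multigraph is Eulerian and $(2k-4)$-edge-connected. By Lov\'asz's splitting-off theorem \cite{Lov}, any node of even degree can be split off completely while keeping this connectivity among the other nodes. Splitting off increases no cut. Do this for all nodes other than the tips of the edges owned by $w$. At most $N\le2b_w+26$ nodes remain.

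The randomized algorithm of Asadpour et al.\ \cite{AGM} gives the conclusion of Theorem~\ref{thm:thin} on $N$ nodes, with $\alpha$ replaced by $O(\log N/\log\log N)$. The calculation in Lemma~\ref{lem:order} then gives a suitable order. Thus Theorem~\ref{thm:main} holds with violation $O(\log b_v/\log\log b_v)$, read as $O(1)$ for bounded $b_v$, independently of \cite{OAI1,OAI2}.
\end{remark}

\section{Discussion}

We have shown that the additive integrality gap of \eqref{lp1} is bounded by a constant, although the gap is $\Omega(k)$ for general requirements. The two settings have the same local obstruction. In the $K_{2,2k}$ example, each of the $2k$ middle nodes has the shape of a fork, as does each node $v_i$ in Remark~\ref{rem:stall}.

The difference lies in how these nodes are connected to one another. In the first example, a minimum cut between the two owners can contain any subset of the middle nodes, so no selection is balanced on all such cuts. Under a uniform requirement, the tips are themselves highly connected. A cut of small value can then alternate only a few times along a suitable order, which is the content of Lemma~\ref{lem:order}.

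Our theorem does not treat general edge costs, and in this respect the results of \cite{LZ,KS} remain stronger. Step 2(a) may round up an expensive edge of very small value. Unit costs cause no difficulty. If $x$ minimizes $x(E)$ in \eqref{lp1}, then $x(E)\ge k|V|/2$, and summing the degree bounds of Theorem~\ref{thm:round} gives $|H|\le(1+C/k)\,x(E)$. Whether constant degree violation can be combined with a constant-factor approximation for arbitrary costs remains open.

Finally, our constant depends on the thin tree constant $\alpha$, and we have not optimized it. For $k=1$ the best possible violation is one \cite{FR}. It would be interesting to know whether a comparably small value suffices for all $k$, and whether a constant can be obtained without thin trees.

\end{document}
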